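\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{define}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}

\def\F{{\mathbb F}}\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}
\def\P{{\mathbb P}}\def\A{{\mathbb A}}
\def\cE{{\mathcal E}}\def\cP{{\mathcal P}}\def\cT{{\mathcal T}}
\def\cK{{\mathcal K}}\def\cH{{\mathcal H}}\def\cC{{\mathcal C}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\avg}{avg}

\title{The restriction conjecture over $\mathbb Z/N\mathbb Z$ in dimension three\\ for general $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

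\begin{abstract}
Hickman and Wright were led to the Kakeya problem over $\Z/N\Z$ by a stronger conjecture, the Fourier restriction conjecture for the paraboloid in $(\Z/N\Z)^n$. We prove it for $n=3$ and every odd $N$. For prime powers $N=p^k$ we also obtain, for every exponent $r>3$, an extension estimate whose constant depends on neither $p$ nor $k$. The proof turns the polynomial used for Kakeya sets over $\Z/p^k\Z$ into a weight and establishes a square function inequality for such weights. For large $k$ this rests on a weighted Loomis--Whitney inequality, and for large $p$ on the Hodge index theorem.
\end{abstract}

\section{Introduction}

The restriction problem asks how large an exponential sum with frequencies on a curved surface can be. Over $\Z/N\Z$ it concerns the following operator.

\begin{define}[Extension operator]
For $f:(\Z/N\Z)^{n-1}\to\C$ and $(x,t)\in(\Z/N\Z)^{n-1}\times\Z/N\Z$ let
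$$\cE_Nf(x,t)=\frac1{N^{n-1}}\sum_{\xi}f(\xi)\,e^{2\pi i(x\cdot\xi+t\,\xi\cdot\xi)/N}.$$
The norm $\|\cE_Nf\|_{\ell^r}$ uses counting measure, and $\|f\|_{L^r}$ uses the uniform probability measure.
\end{define}

\begin{conjecture}[Restriction conjecture over $\Z/N\Z$ \cite{HW}]\label{conj}
Let $n\ge2$, $r=2n/(n-1)$ and $\eps>0$. There is a constant $C_{n,\eps}$ such that for all odd $N$ and all $f$,
$$\|\cE_Nf\|_{\ell^r}\le C_{n,\eps}N^\eps\|f\|_{L^r}.$$
\end{conjecture}

Testing with $f=1$ shows that $r$ cannot be lowered and that the factor $N^\eps$ cannot be dropped. Hickman and Wright \cite{HW} observed that the conjecture implies a Kakeya maximal inequality, and this is what brought them to Kakeya sets over $\Z/N\Z$. The Kakeya problem has since been solved: by Dvir \cite{Dvir} for primes, by Dhar and Dvir \cite{DD} for square-free $N$, by Arsovski \cite{Ars} for prime powers, and by Dhar \cite{Dhar,DharMax} for all $N$.

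Much less is known about Conjecture~\ref{conj} itself. The case $n=2$ is in \cite{HW}, as is the Stein--Tomas estimate, which for $n=3$ gives the exponent $4$ in place of $3$. For prime $N$ the conjecture is a form of the finite field problem of Mockenhaupt and Tao \cite{MT}. There the best published exponent we know of, for $n=3$ and $p\equiv3\pmod4$, is $r>10/3$, due to Lewko \cite{Lewko}; see also \cite{MX}. For powers of a fixed prime it is the restriction problem over $\Q_p$, where we know of no published improvement on the Stein--Tomas exponent. Over $\mathbb R$, the Kakeya theorem of Wang and Zahl \cite{WZ} has been followed by manuscripts of OpenAI proving restriction for the elliptic paraboloid, first in dimension three \cite{OAI1} and then in all dimensions \cite{OAI2}.

Our main result settles the three-dimensional case of Conjecture~\ref{conj}.

\begin{thm}[Restriction over $\Z/N\Z$]\label{main}
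For every $\eps>0$ there is a constant $C_\eps$ such that for all odd $N$ and all $f:(\Z/N\Z)^2\to\C$,
$$\|\cE_Nf\|_{\ell^3}\le C_\eps N^\eps\|f\|_{L^3}.$$
\end{thm}

For prime powers, Hickman and Wright also asked for estimates whose constant is independent of both the prime and the exponent. We obtain them for every $r>3$.

\begin{thm}[Uniform restriction over $\Z/p^k\Z$]\label{unif}
For every $r>3$ there is a constant $C_r$ such that for all odd primes $p$, all $k\ge1$ and all $f:(\Z/p^k\Z)^2\to\C$,
$$\|\cE_{p^k}f\|_{\ell^r}\le C_r\|f\|_{L^3}.$$
The same bound holds for the extension operator from $L^3(\Z_p^2)$ to $L^r(\Q_p^3)$.
\end{thm}

The difficulty of general $N$ is uniformity. Theorems for $\F_p$ and for each fixed $\Q_p$ would not imply Theorem~\ref{main}. They would say nothing about $N=p^2$ or $N=p^3$ with $p$ large, where there are several scales and no power of $p$ may be lost in passing between them.

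We do not prove Conjecture~\ref{conj} for $n\ge4$. Our argument uses that a binary quadratic form has at most two null directions, and it uses the Hodge index theorem, which is a statement about surfaces.

\subsection{Proof overview}

The Chinese remainder theorem reduces Theorem~\ref{main} to $N=p^k$, provided the constant does not depend on $p$. Up to logarithms, we must then show that $u=\cE_Nf$ satisfies $\sum_{S}|u|^2\lesssim|S|^{1/3}\|f\|_{L^3}^2$ for every set $S$.

Following Arsovski, we embed $S$ in a torus over a valued field and take a polynomial of degree about $|S|^{1/3}$ that vanishes on it. The valuation of this polynomial is a function $\nu$ on space-time, which we truncate at $N$. It equals $N$ on $S$, but for a typical direction its average on every line in that direction is only about $|S|^{1/3}$. This much is the Kakeya argument of \cite{Ars,Dhar,Sal}. The new step is the inequality
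\begin{equation}\label{eq:over}
\sum|u|^2\nu\le C_\eps N^\eps\sum_\theta\sum|u_\theta|^2\nu .
\end{equation}
Here $\theta$ runs over pieces of the paraboloid that are flat at scale $1/N$, and $u_\theta$ is the part of $u$ with frequencies in $\theta$. Each $|u_\theta|$ is constant along lines, so \eqref{eq:over} gives the theorem. Controlling $|u|^2$ by line averages of a weight is an idea going back to Stein. It works here because our weights are very special.

We prove two bounds for the constant in \eqref{eq:over}. The first is $(Ck^2\log p)^k$, which suffices for bounded $k$. It comes from the fact that a surface of degree $\delta$ in $\F_p^3$ carries at most $2\delta$ times the $\ell^2$ mass of a time slice, apart from a contribution of null planes. To prove this we realize the kernel of $\cE_p\cE_p^*$ as an intersection matrix on a threefold of Deligne--Lusztig type \cite{DL} and apply the Hodge index theorem, in the spirit of Weil's proof of the Riemann hypothesis for curves.

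The second bound is $(pk)^{C_\eps}p^{\eps k}$, which suffices for large $k$. We show that $\nu$ satisfies a weighted Loomis--Whitney inequality in every affine coordinate system. We then run the broad--narrow argument of Bourgain and Guth \cite{BG} with the weight present. The broad part uses the induction on scales of Bennett, Carbery and Tao \cite{BCT}, and the narrow part uses slicing as in Bourgain and Demeter \cite{BD}. The axis-parallel rectangles needed when $p\equiv1\pmod 4$ appear over $\mathbb R$ in the work of Demeter and Wu \cite{DW}.

Our weights are non-archimedean analogues of (the negatives of) plurisubharmonic functions. Pluripotential theory also figures in the recent Euclidean work; see the exposition \cite{XW}. We use no result from that work.

\subsection{Organization of the paper}
Section~\ref{sec:weights} constructs the weights, and Section~\ref{sec:sq} states \eqref{eq:over} precisely. Section~\ref{sec:hodge} proves the estimate for surfaces in $\F_p^3$. Sections~\ref{sec:largep} and~\ref{sec:largek} prove the two bounds for \eqref{eq:over}. Section~\ref{sec:final} proves Theorems~\ref{main} and~\ref{unif}.

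Throughout, $p$ is an odd prime. We give $\Q_p^l$ the maximum norm and the Haar measure with $|\Z_p^l|=1$. All radii are powers of $p$, and $B_R$ is the ball of radius $R$ about the origin. A \emph{box} is the image of $\Z_p^l$ under an invertible affine map. The letter $C$ denotes an absolute constant unless a dependence is indicated.

\section{Weights from the polynomial method}\label{sec:weights}

Fix $k\ge1$. In this section $R=p^k$, $A=9(k+1)$ and $l\le3$. For $a\in\Z_p$ put
$$[a]=(1+w)^a-1\in w\F_p[[w]].$$
For a power series, $\ord$ denotes the least total degree of a monomial in it. Since $(1+w)^{p^j}=1+w^{p^j}$,
\begin{equation}\label{eq:tree}
\ord([a]-[b])=1/|a-b|.
\end{equation}

\begin{define}[Weights]
For $G\in\F_p[[w,Y_1,\dots,Y_l]]$ and $y\in\Z_p^l$ let
$$\nu_G(y)=\min\{R,\ \ord G(w,[y_1],\dots,[y_l])\}.$$
A \emph{weight} (of depth $k$) on $\Z_p^l$ is a pointwise minimum of finitely many functions $\nu_G$.
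\end{define}

By \eqref{eq:tree}, weights are constant on cosets of $p^k\Z_p^l$. Also $\nu_G\ge\min\{R,\ord G\}$. If $\Phi(y)=b+My$ is any affine map from $\Z_p^{l'}$ to $\Z_p^l$, then $\nu_G\circ\Phi=\nu_{G^\Phi}$, where $G^\Phi$ is obtained by the substitution
$$Y_i\mapsto(1+w)^{b_i}\prod_j(1+Y_j)^{M_{ij}}-1 .$$
So weights pull back to weights. We may therefore speak of weights on any box, and they restrict to weights on smaller boxes and on slices.

The next lemma is the argument behind the Schwartz--Zippel lemma with multiplicities \cite{DKSS}.

\begin{lem}\label{lem:lex}
Let $P\in\F_p[Y_1,\dots,Y_l]$ be nonzero. There are an exponent $\gamma$ occurring in $P$ and, for each $c\in\F_p^l$, an exponent $\beta(c)$ occurring in $P(c+Y)$, such that $\beta_i(c)$ depends only on $c_1,\dots,c_i$ and $\sum_{c_i\in\F_p}\beta_i(c)\le\gamma_i$.
\end{lem}
\begin{proof}
Let $\gamma$ be the leading exponent in the lexicographic order in which $Y_1$ is least significant. The coefficient of $Y_2^{\gamma_2}\cdots Y_l^{\gamma_l}$ is a polynomial of degree $\gamma_1$ in $Y_1$. Let $\beta_1$ be its order of vanishing at $c_1$. The coefficient of $Y_1^{\beta_1}$ in $P(c_1+Y_1,Y_2,\dots,Y_l)$ has leading exponent $(\gamma_2,\dots,\gamma_l)$. Apply induction on $l$ to it.
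\end{proof}

Let $\cT=\{[a]:0\le a<R\}$, and let $\pi_i$ be the projection that forgets the $i$th coordinate. For $X=\cT^l$ the following lemma is a Schwartz--Zippel lemma for valuations, of the kind used in \cite{Ars,Sal}. We need it for arbitrary $X$.

\begin{lem}[Valuations and projections]\label{lem:key}
For nonzero $G\in\F_p[[w,Y_1,\dots,Y_l]]$ and nonempty $X\subseteq\cT^l$,
$$\sum_{x\in X}\min\{R,\ord G(w,x)\}\le AR\,\ord(G)\max_i\#\pi_i(X).$$
\end{lem}
\begin{proof}
For $y\in\cT^l$ write $G(w,y+Y)=\sum_\alpha g_\alpha(w)Y^\alpha$. For $r\in(0,\infty)^l$ put
$$\varphi(y,r)=\min_\alpha\,(\ord g_\alpha+\alpha\cdot r).$$
Let $\mathcal M(y,r)$ be the finite set of minimizers, and let $P_{y,r}=\sum_{\alpha\in\mathcal M(y,r)}\bar g_\alpha Y^\alpha$, where $\bar g_\alpha$ is the lowest nonzero coefficient of $g_\alpha$. We use two facts.

(i) Let $r'=r+sa$ with $s>0$, and let $\alpha\in\mathcal M(y,r)$ and $\gamma\in\mathcal M(y,r')$. Then $\varphi(y,r')\le\varphi(y,r)+s\,a\cdot\alpha$ and $a\cdot\gamma\le a\cdot\alpha$. The first is clear. The second follows by adding the two inequalities that express the minimality of $\alpha$ and $\gamma$.

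(ii) Suppose $\ord(y_i'-y_i)\ge r_i$ for all $i$, and let $c_i$ be the coefficient of $w^{r_i}$ in $y_i'-y_i$ (zero if $r_i\notin\Z$). Then $\varphi(y',r)=\varphi(y,r)$ and $P_{y',r}(Y)=P_{y,r}(c+Y)$. Indeed, give $w$ degree $1$ and $Y_i$ degree $r_i$. Translation by $y'-y$ acts on the part of lowest degree by $Y_i\mapsto Y_i+c_iw^{r_i}$, and $P_{y,r}$ is that part evaluated at $w=1$.

Let $h(r)$ be the number of pairs $(i,j)$ with $0\le j\le k$ and $r_i<p^j$.

\begin{claim}
Let $y\in X\subseteq\cT^l$, and suppose $\ord(x_i-y_i)>r_i$ for all $x\in X$ and all $i$. Then for every $\alpha\in\mathcal M(y,r)$,
$$\sum_{x\in X}\min\{R,\ord G(w,x)\}\le\#X\cdot\varphi(y,r)+h(r)R\sum_i\alpha_i\,\#\pi_i(X).$$
\end{claim}
We argue by induction on $h(r)$. If $h(r)=0$ then every $r_i\ge R$. Hence $X=\{y\}$ and $\min\{R,\ord g_0\}\le\varphi(y,r)$, as required.

Otherwise put $b_i=\#\pi_i(X)$ and $a=b/\#X$. For each $i$ with $r_i<R$, let $q_i$ be the least of $1,p,\dots,R$ that exceeds $r_i$. By \eqref{eq:tree}, all $x\in X$ satisfy $\ord(x_i-y_i)\ge q_i$, so $x_i$ takes at most $R/q_i$ values. Therefore $a_i\ge q_i/R$. Let $s$ be the least of the numbers $(q_i-r_i)/a_i$, and put $r'=r+sa$. Then $0<s\le R$ and $h(r')<h(r)$. Moreover $\ord(x_i-y_i)\ge r_i'$ for all $x\in X$ and all $i$.

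Colour $x\in X$ by the vector $c$ of coefficients of $w^{r'_i}$ in $x_i-y_i$. In each nonempty colour class $X^c$ choose a point $y^c$. The pair $(X^c,y^c)$ satisfies the hypothesis of the claim for $r'$. Apply Lemma~\ref{lem:lex} to $P_{y,r'}$. By (ii) this gives $\gamma\in\mathcal M(y,r')$ and $\beta(c)\in\mathcal M(y^c,r')$. Along a line in the $i$th coordinate direction only the colour $c_i$ varies. So each such line meeting $X$ contributes at most $\gamma_i$ to $\sum_c\beta_i(c)\,\#\pi_i(X^c)$, and this sum is at most $\gamma_ib_i$. Summing the induction hypothesis over the classes and using (ii) and then (i), we bound the left side of the claim by
$$\#X\cdot\varphi(y,r')+(h(r)-1)R\,b\cdot\gamma\le\#X\cdot\varphi(y,r)+s\,b\cdot\alpha+(h(r)-1)R\,b\cdot\alpha .$$
Since $s\le R$, the claim follows.

Now take $r=(\frac12,\dots,\frac12)$ and any $y\in X$. Translation by $y$ preserves $\ord G$, so $\varphi(y,r)\le\ord G$ and $\sum_i\alpha_i\le2\ord G$. Since $h(r)=l(k+1)$ and $\#X\le R\,\#\pi_1(X)$, the lemma follows.
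\end{proof}

\begin{cor}[Weighted Loomis--Whitney inequality]\label{cor:LW}
We have $\int_{\Z_p^l}\nu_G\le A\ord G$. Every weight $\nu$ on $\Z_p^l$ satisfies $\int\nu\le A\min\nu$. If $f_1,\dots,f_l\ge0$ are integrable and $f_i$ does not depend on the $i$th coordinate, then
$$\int\nu\,\min_if_i\le A\,(\min\nu)\sum_i\int f_i .$$
\end{cor}
\begin{proof}
The first statement is Lemma~\ref{lem:key} with $X=\cT^l$. For the others, choose $G$ with $\nu\le\nu_G$ and $\min\nu=\min\nu_G$. If $\ord G\ge R$ then $\nu$ is constant and there is nothing to prove. Otherwise $\ord G\le\min\nu$, which gives the second statement.

Averaging the $f_i$ over cosets of $p^k\Z_p^l$ can only increase the left side of the last inequality, so we may assume that they are constant on these cosets. For $\lambda>0$ let $X_\lambda=\{\min_if_i>\lambda\}$. Its $i$th projection has measure at most $|\{f_i>\lambda\}|$. Lemma~\ref{lem:key} therefore gives $\int_{X_\lambda}\nu_G\le A\ord(G)\sum_i|\{f_i>\lambda\}|$. Integrate in $\lambda$.
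\end{proof}

For a weight $\nu$ on $\Z_p^3$ and a direction $v\in\Z_p^2$ define
$$\nu^*(v)=\max_{b\in\Z_p^2}\int_{\Z_p}\nu(b+tv,t)\,dt .$$
The next lemma contains the Kakeya input. The use of random translates in its proof follows \cite{EOT}.

\begin{lem}[The weight of a set]\label{lem:set}
Let $S\subseteq\Z_p^3$ be a union of $s\ge1$ cosets of $p^k\Z_p^3$. There is a weight $\nu_S$ with $\nu_S=R$ on $S$ and $\|\nu_S^*\|_{L^3(\Z_p^2)}\le CA^2(s\log R)^{1/3}$.
\end{lem}
\begin{proof}
Let $\nu_S$ be the minimum of all the functions $\nu_G$ that equal $R$ on $S$. There are only finitely many such functions, so $\nu_S$ is a weight. It increases with $S$, and its construction commutes with the shears $(x,t)\mapsto(x+ta,t)$, $a\in\Z_p^2$. We first show that
\begin{equation}\label{eq:L1}
\int_{\Z_p^2}\nu_S^*\le3A^2s^{1/3}.
\end{equation}
Choose an integer point $z$ with nonnegative coordinates in each of the $s$ cosets. Let $\Delta=\lfloor3s^{1/3}\rfloor$, so that $\binom{\Delta+3}{3}>s$. By linear algebra over $\F_p(w)$ there is a nonzero $G\in\F_p[w][Y_1,Y_2,Y_3]$, of degree at most $\Delta$ in $Y$, that vanishes at all the points $([z_1],[z_2],[z_3])$. After dividing by a power of $w$, we may assume that $G(0,Y)\ne0$. Then $\nu_S\le\nu_G$, and $G_\infty(w,Y_1,Y_2):=G(0,Y_1,Y_2,w)$ has order at most $\Delta$.

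For the line $\Phi(t)=(b+tv,t)$, setting $w=0$ in $G^\Phi(w,Y)$ gives
$$G_\infty\big(Y,(1+Y)^{v_1}-1,(1+Y)^{v_2}-1\big).$$
Hence $\min\{R,\ord G^\Phi\}\le\nu_{G_\infty}(v)$. Corollary~\ref{cor:LW} gives $\nu_G^*(v)\le A\nu_{G_\infty}(v)$ and $\int\nu_{G_\infty}\le A\Delta$, which proves \eqref{eq:L1}.

Now suppose that $X=\{\nu_S^*\ge\lambda\}$ is nonempty. The expected measure of the union of $\lceil1/|X|\rceil$ random translates of $X$ is at least $1-1/e$. So some $2/|X|$ or fewer translates cover half of $\Z_p^2$. Let $S'$ be the union of the corresponding shears of $S$. Then $\nu_{S'}^*\ge\lambda$ on half of $\Z_p^2$, and \eqref{eq:L1} gives $\lambda/2\le3A^2(2s/|X|)^{1/3}$. Thus $|X|\le CA^6s\lambda^{-3}$. Since $\nu_S^*\le R$, integrating over $1\le\lambda\le R$ finishes the proof.
\end{proof}

\section{A weighted square function inequality}\label{sec:sq}

Let $\chi$ be the standard character of $\Q_p$, with kernel $\Z_p$. We consider three quadratic forms in $d$ variables:
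$$Q_1=\xi^2\quad(d=1),\qquad Q_{\rm e}=\xi_1^2+\xi_2^2\quad(d=2,\ p\equiv3\bmod4),\qquad Q_{\rm h}=\xi_1\xi_2\quad(d=2).$$
In each case the linear map $\nabla Q$ lies in $\mathrm{GL}_d(\Z_p)$. Also $|Q_{\rm e}(\xi)|=|\xi|^2$. For $f\in L^2(\Z_p^d)$ and $\theta\subseteq\Z_p^d$ write
$$u(x,t)=Ef(x,t)=\int_{\Z_p^d}f(\xi)\chi\big(x\cdot\xi+tQ(\xi)\big)\,d\xi,\qquad u_\theta=E(f1_\theta).$$

\begin{define}[Flat pieces and the constant $D_Q$]
Let $R=p^j$ with $0\le j\le k$. For $Q_1$ and $Q_{\rm e}$, let $\cP_R$ be the set of balls of radius $p^{-\lceil j/2\rceil}$ in $\Z_p^d$. For $Q_{\rm h}$, let $\cP_R$ be the set of \emph{rectangles} (products of two balls) of area $1/R$ in $\Z_p^2$. Let $D_Q(R)$ be the least constant such that
$$\int_{B_R}|u|^2\nu\le D_Q(R)\sum_{\theta\in\cP_R}\int_{B_R}|u_\theta|^2\nu$$
for all $f$ and all weights $\nu$ of depth $k$ on $B_R\subset\Q_p^{d+1}$.
\end{define}

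Modulating $f$ translates $u$, so the same inequality holds on every ball of radius $R$.

\begin{thm}[Weighted square function inequality]\label{thm:sq}
For every $\eps>0$ there is a constant $C_\eps$ such that $D_Q(p^k)\le C_\eps p^{\eps k}$ for $Q\in\{Q_{\rm e},Q_{\rm h}\}$, all odd $p$ and all $k\ge1$.
\end{thm}

We record some elementary facts. If $\theta$ is a ball of radius $1/\rho\le1$, then $|u_\theta|$ is constant on balls of radius $\rho$. On each such ball, the functions $u_\theta$ for different balls $\theta$ of radius $1/\rho$ are orthogonal. The family $\cP_R$ contains a partition of $\Z_p^d$ into at most $pR$ sets, each a union of balls of radius $1/R$. Hence $D_Q(1)=1$, $D_Q(R)\le pR$, and
\begin{equation}\label{eq:orth}
\Big(\min_{B_R}\nu\Big)\int_{B_R}|u|^2\le\sum_{\theta\in\cP_R}\int_{B_R}|u_\theta|^2\nu .
\end{equation}

\begin{lem}[Rescaling]\label{lem:resc}
Let $\sigma$ be a ball of radius $\Lambda^{-1/2}$ or, if $Q=Q_{\rm h}$, a rectangle of area $1/\Lambda$. If $1\le\Lambda\le R$, then
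$$\int_{B_R}|u_\sigma|^2\nu\le D_Q(R/\Lambda)\sum_{\theta\in\cP_R,\ \theta\subseteq\sigma}\int_{B_R}|u_\theta|^2\nu .$$
\end{lem}
\begin{proof}
Write $\sigma=\xi_0+a\Z_p^d$, where $a$ is a diagonal matrix with $Q(a\eta)=\lambda Q(\eta)$ and $|\lambda|=1/\Lambda$. In the variables $X=a(x+t\nabla Q(\xi_0))$ and $T=\lambda t$, the function $|u_\sigma|$ is the modulus of an extension from $\Z_p^d$. The preimage of $B_{R/\Lambda}$ under this change of variables is a subgroup of $B_R$, and $\nu$ is a weight on each of its cosets. Apply the definition of $D_Q(R/\Lambda)$ on each coset and sum.
\end{proof}

\section{Extension estimates on surfaces in $\F_p^3$}\label{sec:hodge}

The notation of this section is local to it. Let $Q\in\{Q_{\rm e},Q_{\rm h}\}$ and $\psi(a)=e^{2\pi ia/p}$. For $f:\F_p^2\to\C$ put
$$u(x,t)=p^{-2}\sum_\xi f(\xi)\psi(x\cdot\xi+tQ(\xi)),\qquad\|f\|^2=p^{-2}\sum_\xi|f(\xi)|^2 .$$
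Then $\sum_x|u(x,t)|^2=\|f\|^2$ for every $t$.

\begin{thm}[Mass on a surface]\label{thm:surf}
Let $G\in\overline\F_p[x_1,x_2,t]$ be nonzero of degree $\delta$, and let $\omega:\F_p^3\to[0,1]$ be supported on its zero set. Then
$$\sum_z\omega(z)|u(z)|^2\le2\delta\|f\|^2+2\sum_\sigma\sum_z\omega(z)|u_\sigma(z)|^2 .$$
Here $\sigma$ runs over the axis-parallel lines of $\F_p^2$ if $Q=Q_{\rm h}$, and the last term is absent if $Q=Q_{\rm e}$.
\end{thm}

\subsection{The kernel as an intersection matrix}

For $Q_{\rm h}$ put $\kappa=1$, $(y_1,y_2)=(x_1,x_2)$ and $\psi_0(a)=\psi(-a)$. For $Q_{\rm e}$ put $\kappa=-1$, $(y_1,y_2)=(x_1+ix_2,x_1-ix_2)$ with $i^2=-1$ in $\F_{p^2}$, and $\psi_0(a)=\psi(-a/4)$. Evaluating Gauss sums, the kernel $\cK(x,t)=p^{-2}\sum_\xi\psi(x\cdot\xi+tQ(\xi))$ is given by
\begin{equation}\label{eq:kernel}
\cK(x,t)=\frac\kappa p\,\psi_0(y_1y_2/t)\quad(t\ne0),\qquad\cK(x,0)=1_{x=0}.
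\end{equation}

We work over $\overline\F_p$, and a superscript $F$ raises all entries to the power $p$. To a matrix
$$M=\begin{pmatrix}y_1&t\\v&y_2\end{pmatrix}$$
attach the line $\ell(M)=\{(a,aM)\}$ in $\P^3$, where $a$ runs over nonzero row vectors. These are exactly the lines that miss $L_\infty=\{X_1=X_2=0\}$. The lines $\ell(M)$ and $\ell(M')$ meet if and only if $\det(M-M')=0$.

Define a map $\phi$ by $(t,v)\mapsto(t^p,v^p)$ together with
$$(y_1,y_2)\mapsto(y_1^p,y_2^p)\ \text{ for }Q_{\rm h},\qquad(y_1,y_2)\mapsto(y_2^p,y_1^p)\ \text{ for }Q_{\rm e}.$$
Its fixed points correspond to the pairs $z=(x,t)\in\F_p^3$, $v\in\F_p$. We call the corresponding lines $L_{z,v}$ \emph{rational}. For rational lines define $\Gamma(L,L')$ to be $p+\kappa$ if $L=L'$, to be $\kappa$ if $L$ and $L'$ are distinct and meet, and to be $0$ otherwise. Then
\begin{equation}\label{eq:gram}
\sum_{v\in\F_p}\Gamma(L_{z,0},L_{z',v})\psi_0(v)=p\,\cK(z'-z).
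\end{equation}
Indeed, if $t\ne t'$ then exactly one $v$ contributes, and we use \eqref{eq:kernel}. If $t=t'$ and $z\neq z'$ then $\Gamma$ does not depend on $v$, and the sum is $0$. If $z=z'$ the sum is $(p+\kappa)-\kappa=p$.

We now define a smooth irreducible projective threefold $V$ whose points are pairs $(P,\ell)$, with $P$ a point on a line $\ell\subset\P^3$. Let $h$ be the pullback to $V$ of the Pl\"ucker class of $\ell$. For a rational line $L$, let $C_L=\{(P,L):P\in L\}$.

\smallskip
\emph{The case $Q_{\rm h}$.} Let $V=\{(P,\ell):P,P^F\in\ell\}$. In an affine chart the condition says that $P^F-P$ is parallel to $\ell$. The map $P\mapsto P^F-P$ is \'etale, so $V$ is the blow-up of $\P^3$ at its $\F_p$-points. Each exceptional divisor $E_P$ is the plane of lines through $P$, and $E_P^2h=-1$. The curve $C_L$ is the strict transform of $L$, whose normal bundle has degree $2-2(p+1)$. Put $D_L=\sum_{P\in L(\F_p)}E_P$.

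\smallskip
\emph{The case $Q_{\rm e}$.} Let
$$\langle X,P\rangle=X_3P_2^p+X_4P_1^p-X_1P_4^p-X_2P_3^p .$$
The surface $\cH=\{\langle P,P\rangle=0\}$ is smooth of degree $p+1$, and its tangent plane at $P$ is $\{\langle\cdot,P\rangle=0\}$. With $J=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, direct calculation gives
\begin{equation}\label{eq:herm}
\langle(a',a'M),(a,aM)\rangle=a'(M-\phi M)J(a^F)^{\mathsf T}.
\end{equation}
So every rational line $L$ lies on $\cH$, and $L^2=1-p$ by adjunction. Let $V$ be the set of pairs $(P,\ell)$ with $P\in\cH$ and $\ell$ a line through $P$ in the tangent plane at $P$. This is a $\P^1$-bundle over $\cH$, and $h$ has degree one on its fibres. The normal bundle of $C_L$ is an extension of $N_{L/\cH}$, of degree $1-p$, by $\mathrm{Hom}(T_L,N_{L/\cH})$, of degree $-1-p$. Let $D_L$ be the pullback of $L$ from $\cH$.

\smallskip
In both cases the curves $C_L$ are smooth and disjoint, and the descriptions above give
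\begin{equation}\label{eq:int}
h\cdot C_L=0,\qquad\deg N_{C_L/V}=-2p,\qquad D_L\cdot C_{L'}=\kappa\,\Gamma(L,L'),\qquad D_L\cdot D_{L'}\cdot h=-\Gamma(L,L').
\end{equation}
The group $T=\F_p$ acts on $\P^3$ by $X_3\mapsto X_3+cX_2$. This induces an action on $V$, and on the matrices $M$ it is $v\mapsto v+c$.

\subsection{Applying the Hodge index theorem}

Regard $G$ as a polynomial in $y_1,y_2,t$. Up to sign these are Pl\"ucker coordinates of $\ell(M)$. So $G$, homogenized in degree $\delta$, defines a $T$-invariant effective divisor $Z_G$ on $V$ of class $\delta h$. Put
$$n(y)=\big((\phi y)_1-y_1\big)\big((\phi y)_2-y_2\big).$$

\begin{lem}\label{lem:inv}
Let $G$ be irreducible of degree $\delta<p$ and not a polynomial in $t$ alone. Suppose that for some $t_0\in\F_p$ the plane curve $G(y,t_0)=0$ has a component $\gamma$ on which $n$ does not vanish identically. Then every irreducible component of $Z_G$ is $T$-invariant.
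\end{lem}
\begin{proof}
First consider surfaces in $V$ on which $\ell$ always meets $L_\infty$. For $Q_{\rm h}$ they are the $E_P$ with $P\in L_\infty$, and the strict transforms of the planes through $L_\infty$ that are defined over $\F_p$. For $Q_{\rm e}$ they are the preimage of $L_\infty\subset\cH$ and one other irreducible surface, because the tangent plane at a point $P\notin L_\infty$ meets $L_\infty$ in exactly one point. All of these are $T$-invariant.

The points of $V$ over $\ell(M)$ are the $P=(a,aM)$ with $a^F(\phi M-M)=0$ in the case $Q_{\rm h}$. By \eqref{eq:herm}, they are those with $(\phi M-M)J(a^F)^{\mathsf T}=0$ in the case $Q_{\rm e}$. So this part of $V$ maps properly onto
$$W=\{\det(\phi M-M)=0\}=\{(t^p-t)(v^p-v)=n(y)\}\subset\A^4 .$$
The map is bijective away from the finitely many fixed points of $\phi$, over which the fibres are curves. It therefore suffices to show that the two-dimensional components of $W\cap\{G=0\}$ are $T$-invariant.

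Where $t\in\F_p$, the equations do not involve $v$, so components lying there are invariant. The rest of $W\cap\{G=0\}$ is the \'etale cover $v^p-v=n(y)/(t^p-t)$ of an open part of the surface $G=0$. Take a prime divisor over $\gamma$ on the normalization of that surface. Along it $n$ is a unit. The order of $t-t_0$ is positive and at most the multiplicity of $\gamma$ in $G(y,t_0)$, which is at most $\delta<p$. So $n(y)/(t^p-t)$ has a pole of order prime to $p$, and it is not of the form $v^p-v$ in the function field. Hence the cover is irreducible, and in particular invariant.
\end{proof}

We use the Hodge index theorem in the following form. Let $\Sigma$ be an irreducible surface in a smooth projective threefold, $H$ an ample divisor, and $\beta$ a real linear combination of divisors. If $\beta\cdot H\cdot\Sigma=0$, then $\beta^2\cdot\Sigma\le0$. This follows from \cite[Theorem~V.1.9]{Har} applied on a resolution of $\Sigma$ \cite{Lip}, where the pullback of $H$ has positive square.

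\begin{lem}\label{lem:hodge}
Under the hypotheses of Lemma~\ref{lem:inv}, let $X$ be the set of zeros of $G$ in $\F_p^3$. Then $\sum_{z\in X}|u(z)|^2\le2\delta\|f\|^2$.
\end{lem}
\begin{proof}
By duality it suffices to show that the Hermitian matrix $\cK_X=(\cK(z'-z))_{z,z'\in X}$ has no eigenvalue above $2\delta$.

Blow up $V$ along the curves $C_L$ with $L=L_{z,v}$, $z\in X$, $v\in\F_p$, and let $F_L$ be the exceptional divisors. The action of $T$ lifts. For divisors $D,D'$ pulled back from $V$, the standard formulas for the blow-up of a smooth curve give
$$D\cdot D'\cdot F_L=0,\qquad D\cdot F_L^2=-D\cdot C_L,\qquad F_L^3=-\deg N_{C_L/V}=2p .$$
The divisor $Z_G$ contains each of these curves. So its strict transform $\widetilde Z$ has class $\delta h-\sum\mu_LF_L$ with all $\mu_L\ge1$.

Given $g\in\C^X$, define
$$\alpha=\sum_{z\in X}\sum_{v\in\F_p}g(z)\psi_0(v)D_{L_{z,v}},\qquad\beta=\alpha+\sum_L\frac{\alpha\cdot C_L}{2p}\,F_L .$$
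By \eqref{eq:gram} and \eqref{eq:int},
\begin{equation}\label{eq:alpha}
\alpha\cdot C_{L_{z,v}}=\kappa p\,\psi_0(v)\,(\cK_Xg)(z),\qquad\alpha\cdot\bar\alpha\cdot h=-p^2\langle\cK_Xg,g\rangle .
\end{equation}
Thus $T$ acts on $\beta$ by a nontrivial character. Let $H$ be a $T$-invariant ample divisor and $\Sigma$ a component of $\widetilde Z$. By Lemma~\ref{lem:inv}, $\Sigma$ is $T$-invariant, so $\beta\cdot H\cdot\Sigma=0$. The Hodge index theorem, applied to the real and imaginary parts of $\beta$, gives $\beta\cdot\bar\beta\cdot\Sigma\le0$.

The blow-up formulas give $\beta\cdot\bar\beta\cdot h=\alpha\cdot\bar\alpha\cdot h$ and $\beta\cdot\bar\beta\cdot F_L=-|\alpha\cdot C_L|^2/(2p)$. Summing over the components of $\widetilde Z$, we get
$$0\ge\beta\cdot\bar\beta\cdot\widetilde Z=\delta\,\alpha\cdot\bar\alpha\cdot h+\sum_L\mu_L\frac{|\alpha\cdot C_L|^2}{2p}.$$
By \eqref{eq:alpha} and $\mu_L\ge1$, this implies $\|\cK_Xg\|^2\le2\delta\langle\cK_Xg,g\rangle$ for every $g$.
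\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surf}]
Split $\omega$ among the irreducible factors of $G$. Both sides are additive, so we may assume that $G$ is irreducible and has a zero in $\F_p^3$. If $\delta\ge p/2$, we use $\sum_z|u|^2=p\|f\|^2$. If $G$ is a polynomial in $t$ alone, its zero set is one time slice. So assume that neither holds.

For $Q_{\rm e}$, the two factors of $n$ are irreducible of degree $p>\delta$. The hypothesis of Lemma~\ref{lem:inv} therefore holds, with $t_0$ the time coordinate of any zero of $G$ in $\F_p^3$, and Lemma~\ref{lem:hodge} finishes the proof.

For $Q_{\rm h}$, we are likewise done unless for each $t_0\in\F_p$ the curve $G(x,t_0)=0$ is a union of axis-parallel lines. In that case write $G=\sum G_{ij}(t)x_1^ix_2^j$. The matrix $(G_{ij}(t))$ has rank at most one for $p$ values of $t$. Its $2\times2$ minors have degree at most $2\delta<p$, so they vanish identically. Thus $G$ factors over $\overline\F_p(t)$ as a polynomial in $x_1$ times a polynomial in $x_2$. By Gauss's lemma and symmetry, we may assume that $G=G(x_1,t)$.

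Write $u(x,t)=\sum_{b\in\F_p}\psi(bx_2)U_b(x_1+bt)$, where the $b$th term is $u_\sigma$ for the line $\sigma=\{\xi_2=b\}$. The irreducible curve $G(x_1,t)=0$ meets each line $x_1+bt=a$ in at most $\delta$ points, unless it is that line. This can happen for at most one value $b=b_0$. Let $u'$ be $u$ with the term $b_0$ removed, if there is one. Plancherel's identity in $x_2$ gives
$$\sum_{G(z)=0}|u'(z)|^2=p\sum_{b\ne b_0}\ \sum_{G(x_1,t)=0}|U_b(x_1+bt)|^2\le\delta p\sum_{a,b}|U_b(a)|^2=\delta\|f\|^2 .$$
The theorem now follows from $|u|^2\le2|u'|^2+2|u-u'|^2$.
\end{proof}

\section{Bounds for large primes}\label{sec:largep}

To pass from weights to surfaces we use a Frobenius argument in the style of Hochster and Huneke \cite{HH}.

\begin{lem}[Removing multiplicities]\label{lem:mult}
Let $P\in\F_p[Y_1,Y_2,Y_3]$ be nonzero of degree at most $m$, and let $\mu\ge1$. Some nonzero polynomial of degree at most $3m/\mu$ vanishes at every $c\in\F_p^3$ with $\mult_cP\ge\mu$.
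\end{lem}
\begin{proof}
Let $q$ be a power of $p$ and $j=\lceil3q/\mu\rceil$. Write $P^j=\sum_\beta Y^\beta P_\beta^q$, with $\beta\in\{0,\dots,q-1\}^3$. If $\mult_cP\ge\mu$, then $P^j$ lies in the ideal generated by the three polynomials $(Y_i-c_i)^q$. Modulo this ideal the $Y^\beta$ form a basis and $P_\beta^q\equiv P_\beta(c)$. Hence every $P_\beta$ vanishes at $c$. Some $P_\beta$ is nonzero, and its degree is at most $3m/\mu+m/q$. Degrees are integers, so it suffices to take $q$ large.
\end{proof}

\begin{prop}\label{prop:largep}
For $Q\in\{Q_{\rm e},Q_{\rm h}\}$ we have $D_Q(p^k)\le(Ck^2\log p)^k$.
\end{prop}
\begin{proof}
We first show that $D_Q(p)\le Ck^2\log p$. Identify $B_p$ with $\Z_p^3$ by scaling. On $B_p$ the function $u$ depends only on the class $c\in\F_p^3$ of a point. It is the finite field extension of the function $\bar f$ obtained by averaging $f$ over cosets of $p\Z_p^2$. For $Q_{\rm h}$, the members of $\cP_p$ correspond to the axis-parallel lines of $\F_p^2$. Let $\bar\nu(c)$ be the average of $\nu$ over the class $c$.

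Choose $G$ with $\nu\le\nu_G$ and $\min\nu=\min\nu_G$, and put $m=\ord G$. If $m\ge p^k$, then $\nu$ is constant and \eqref{eq:orth} suffices. So assume $m<p^k$, in which case $m\le\min\nu$. Let $P(Y)$ be the homogeneous part of $G$ of degree $m$, evaluated at $w=1$. We claim that
\begin{equation}\label{eq:child}
\bar\nu(c)\le A(m+p\mult_cP).
\end{equation}
Lift $c$ to an integer point and put $\mu=\mult_cP$. The part of degree $m$ of $G(w,[c]+Y)$ is $w^mP(c+Y/w)$. It contains a monomial $w^{m-\mu}Y^\beta$ with $|\beta|=\mu$. For $\Phi(y)=c+py$, the series $G^\Phi$ is obtained from $G(w,[c]+Y)$ by the substitution $Y_i\mapsto(1+w)^{c_i}Y_i^p$. So $G^\Phi$ contains $w^{m-\mu}Y^{p\beta}$, and Corollary~\ref{cor:LW} gives \eqref{eq:child}.

For each power of two $\mu\le m$, let $\omega_\mu$ equal $(\bar\nu-Am)_+/(2Ap\mu)$ on the set where $\mu\le\mult_cP<2\mu$, and $0$ elsewhere. By \eqref{eq:child} we have $0\le\omega_\mu\le1$ and
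$$(\bar\nu-Am)_+=\sum_\mu2Ap\mu\,\omega_\mu .$$
By Lemma~\ref{lem:mult}, $\omega_\mu$ is supported on a surface of degree at most $3m/\mu$. There are at most $Ck\log p$ values of $\mu$, and $p\|\bar f\|^2=\sum_c|u(c)|^2$. Theorem~\ref{thm:surf} therefore gives
$$\sum_c\bar\nu|u|^2\le CAk(\log p)\,m\sum_c|u|^2+2\sum_{\sigma\in\cP_p}\sum_c\bar\nu|u_\sigma|^2 .$$
Since $m\le\min\nu$, inequality \eqref{eq:orth} shows that $D_Q(p)\le Ck^2\log p$.

Now apply this bound on each ball of radius $p$ in $B_R$, and then apply Lemma~\ref{lem:resc}. For $Q_{\rm e}$ and $R\ge p^2$ we get $D_Q(R)\le D_Q(p)D_Q(R/p^2)$. For $Q_{\rm h}$ and $R\ge p$ we get $D_Q(R)\le2D_Q(p)D_Q(R/p)$, since a rectangle lies in at most two members of $\cP_p$. Iterate.
\end{proof}

\section{Bounds for high powers}\label{sec:largek}

\begin{prop}\label{prop:largek}
For every $\eps>0$ there is a constant $C_\eps$ such that $D_Q(R)\le(pk)^{C_\eps}R^\eps$ for $Q\in\{Q_1,Q_{\rm e},Q_{\rm h}\}$ and all $R\le p^k$.
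\end{prop}

We prove this first for $d=1$ and then for $d=2$. Fix $0<\eps<1$ and $R=p^j$ with $j\ge1$. In this section $\lesssim$ hides a factor $(pk)^{C_\eps}$, which in particular absorbs powers of $A$ and $\log R$. Constants in $O(\eps)$ are absolute, so it suffices to prove $D_Q(R)\lesssim R^{O(\eps)}$. Put
$$H=p^{\lceil\eps^3j\rceil},\qquad K=p^{\lceil\eps^2j\rceil},\qquad M=p^{\lceil\eps j\rceil}K^2 .$$
Then $H\le K$ and $R^\eps\le M\lesssim R^{3\eps}$. The letter $\sigma$ denotes a frequency ball of radius $1/K$, and $\tau$ one of radius $1/M$. Fix a point $\xi_\tau$ in each $\tau$.

Let $M\le R'\le R$, and let $\nu$ be a weight on $B_{R'}$. Write
$$I=\avg_{B_{R'}}|u|^2,\qquad\mathfrak S=\sum_{\theta\in\cP_{R'}}\int_{B_{R'}}|u_\theta|^2\nu .$$
We may assume $I>0$. By Corollary~\ref{cor:LW} and \eqref{eq:orth},
\begin{equation}\label{eq:I}
I\int_{B_{R'}}\nu\le A\,\mathfrak S .
\end{equation}
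Let $J$ be the largest integer with $M^J\le R'$, so that $1\le J\le1/\eps$. For $1\le i\le J$ let $m_\tau^i(z)$ be the average of $|u_\tau|^2$ over the ball of radius $M^i$ containing $z$. Note that $m_\tau^1=|u_\tau|^2$. Call $(\tau_0,\dots,\tau_d)$ \emph{transverse} if
$$|\det(\xi_{\tau_1}-\xi_{\tau_0},\dots,\xi_{\tau_d}-\xi_{\tau_0})|\ge K^{-d}.$$

\begin{lem}[Broad estimate]\label{lem:broad}
Let $(\tau_0,\dots,\tau_d)$ be transverse and let $a_1,\dots,a_J>0$. Let $\Omega$ be the set of $z\in B_{R'}$ such that $a_i\le m_{\tau_s}^i(z)<2a_i$ for all $i$ and $s$. Then $a_1\int_\Omega\nu\lesssim R^{O(\eps)}\mathfrak S$.
\end{lem}
\begin{proof}
Put $e_s=(-\nabla Q(\xi_{\tau_s}),1)$ and $\rho=M^i$, where $i<J$. We first show that $m^i_{\tau_s}$ is invariant under translation by $\lambda e_s$ whenever $|\lambda|\le\rho M$. By orthogonality, $m^i_{\tau_s}=\sum_\theta|u_\theta|^2$, summed over the balls $\theta\subseteq\tau_s$ of radius $1/\rho$. The translation adds $\lambda(Q(\xi-\xi_{\tau_s})-Q(\xi_{\tau_s}))$ to the phase. As $\xi$ runs over $\theta$, the value $Q(\xi-\xi_{\tau_s})$ varies by at most $1/(\rho M)$. So $|u_\theta|$ is unchanged.

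Let $B$ be a ball of radius $\rho M$. By transversality, the subgroup $\{\sum_s\lambda_se_s:|\lambda_s|\le\rho M\}$ has index at most $K^d$ in $B_{\rho M}$. On each of its cosets $B'\subseteq B$, apply Corollary~\ref{cor:LW} in the coordinates $\lambda_s$. Since $\min_{B'}\nu\le K^d\avg_B\nu$, summing over the cosets gives
\begin{equation}\label{eq:step}
\int_B\nu\,\min_sm^i_{\tau_s}\le AK^d\Big(\sum_sm_{\tau_s}^{i+1}(B)\Big)\int_B\nu .
\end{equation}
Let $\Omega_i$ be the set where the conditions defining $\Omega$ hold at the levels $i,\dots,J$. It is a union of balls of radius $M^i$, and $\Omega=\Omega_1\subseteq\dots\subseteq\Omega_J$. Summing \eqref{eq:step} over the balls $B\subseteq\Omega_{i+1}$ gives
$$a_i\int_{\Omega_i}\nu\le6AK^d\,a_{i+1}\int_{\Omega_{i+1}}\nu .$$
If $\Omega$ is nonempty, then $a_J\le M^3\avg_{B_{R'}}|u_{\tau_0}|^2\le M^3I$. Since $(6AK^d)^J\lesssim R^{2\eps}$, the lemma follows from \eqref{eq:I}.
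\end{proof}

For $d=2$, a \emph{slab} with direction $e$ is a set $\{\xi_0+\eta_1e+\eta_2e':|\eta_1|\le1,\ |\eta_2|\le1/K\}$, where $e,e'$ is a basis of $\Z_p^2$. Call it \emph{tilted} if $|Q(e)|\ge1/H$. For $Q_{\rm e}$ every slab is tilted. For $Q_{\rm h}$, a slab that is not tilted lies in a \emph{strip}, by which we mean a rectangle with sides $1$ and $1/H$.

\begin{lem}[Narrow estimate]\label{lem:narrow}
Let $d=2$, let $g$ be supported in a tilted slab, and let $B$ be a ball of radius $M$. Then
$$\int_B|Eg|^2\nu\le H\,D_{Q_1}(K^2/H^2)\sum_\sigma\int_B|E(g1_\sigma)|^2\nu .$$
\end{lem}
\begin{proof}
Put $c=Q(e)$ and $K_1=K/H$. Completing the square,
$$Q(\eta_1e+\eta_2e')=c(\eta_1+a\eta_2)^2+c'\eta_2^2\qquad\text{with }|a|,|c'|\le H .$$
Let $X_1$ and $X_2$ be the dot products of $x+t\nabla Q(\xi_0)$ with $e$ and $e'$. The subgroup defined by $|X_1|,\ |X_2-aX_1|,\ |ct|\le K_1^2$ lies in $B_{K^2}$, so its cosets tile $B$. After modulating $g$, it suffices to treat the subgroup itself.

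On it $|tc'\eta_2^2|\le1$. So, up to a term independent of $\eta$, the phase is congruent modulo $\Z_p$ to
$$X_1s+ct\,s^2+(X_2-aX_1)\eta_2,\qquad s=\eta_1+a\eta_2\in\Z_p .$$
On each slice where $X_2-aX_1$ is constant, $|Eg|$ is therefore the modulus of an extension for $Q_1$ in the variables $(X_1,ct)\in B_{K_1^2}$, and $\nu$ is a weight. Apply the definition of $D_{Q_1}(K_1^2)$ on each slice and integrate over the slices. This splits $g$ according to the ball of radius $1/K_1$ that contains $s$. Since $|s-\eta_1|\le1/K_1$, each piece is the sum of $H$ functions $g1_\sigma$. Finish with the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:largek}]
Fix a ball $B\subseteq B_{R'}$ of radius $M$. In each $\sigma$ choose a ball $\tau(\sigma)\subseteq\sigma$ that maximizes $|u_\tau|$ on $B$. For any set $\cC$ of balls $\sigma$, on $B$ we have
\begin{equation}\label{eq:crude}
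\Big|\sum_{\sigma\in\cC}u_\sigma\Big|^2\le M^4\max_{\sigma\in\cC}m^1_{\tau(\sigma)} .
\end{equation}
We sort the balls $\sigma$ into classes. Those with $m^1_{\tau(\sigma)}<I$ form the \emph{small} class. For every other $\sigma$, all the values $m^i_{\tau(\sigma)}$ on $B$ lie in $[R^{-3}I,R^3I]$. Define its \emph{profile} $(a_1,\dots,a_J)$ by $a_i\in2^\Z I$ and $a_i\le m^i_{\tau(\sigma)}<2a_i$, and group these balls by profile. There are at most $(C\log R)^J\lesssim1$ possible profiles.

Call a profile class \emph{broad} if its balls $\tau(\sigma)$ include a transverse tuple. Suppose that a class is not broad. For $d=1$ it consists of one $\sigma$. For $d=2$ it lies in a slab. Indeed, if it has two members, write the difference of the corresponding points $\xi_{\tau(\sigma)}$ as $\lambda e$ with $|e|=1$ and $|\lambda|>1/K$. The determinant condition then puts every other member in the slab through these points with direction $e$.

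For $Q_{\rm h}$, choose a strip containing each non-broad class whose slab is not tilted, and let $U$ be the union of the chosen strips. In the other cases let $U=\emptyset$. Let $\omega$ run over all strips and all squares of side $1/H$. By inclusion--exclusion, $u_U$ is a signed sum of $\lesssim1$ distinct functions $u_\omega$. So $|u_U|^2\lesssim\sum_\omega|u_\omega|^2$ on $B$.

The set $U$ is a union of balls $\sigma$. Hence $u=u_U+\sum_\cC u_\cC$, where $u_\cC$ is the sum of the $u_\sigma$ with $\sigma\in\cC$ and $\sigma\not\subseteq U$. There are three kinds of nonzero terms.
\begin{itemize}
\item For the small class, $|u_\cC|^2\le M^4I$ by \eqref{eq:crude}.
\item For a broad class, $|u_\cC|^2\le2M^4a_1$ by \eqref{eq:crude}. Moreover $B$ lies in the set $\Omega$ of Lemma~\ref{lem:broad} for this profile and one of at most $M^6$ transverse tuples.
\item Any other class is a single $\sigma$ if $d=1$, and lies in a tilted slab if $d=2$. By Lemma~\ref{lem:narrow} and the case $d=1$ of the proposition, $\int_B|u_\cC|^2\nu\lesssim HK^{2\eps}\sum_\sigma\int_B|u_\sigma|^2\nu$.
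\end{itemize}
Apply the Cauchy--Schwarz inequality to the sum over classes, and then sum over $B$. Using \eqref{eq:I} and Lemma~\ref{lem:broad}, we obtain
$$\int_{B_{R'}}|u|^2\nu\lesssim R^{O(\eps)}\mathfrak S+HK^{2\eps}\sum_\sigma\int_{B_{R'}}|u_\sigma|^2\nu+\sum_\omega\int_{B_{R'}}|u_\omega|^2\nu ,$$
where the last sum is present only for $Q_{\rm h}$. Each $\theta\in\cP_{R'}$ lies in at most one $\sigma$ and at most three sets $\omega$. So Lemma~\ref{lem:resc} gives, for $M\le R'\le R$,
$$D_Q(R')\lesssim R^{O(\eps)}+HK^{2\eps}D_Q(R'/K^2)+D_Q(R'/H)+D_Q(R'/H^2).$$

Start from $R'=R$ and iterate until $R'<M$, at which point $D_Q(R')\le pM\lesssim R^{3\eps}$. Each branch of the iteration has at most $\eps^{-3}$ steps, so the hidden factors multiply to $(pk)^{C_\eps}$. A branch uses the second term at most $\eps^{-2}$ times. Its factors $H$ therefore multiply to $\lesssim R^\eps$, and its factors $K^{2\eps}$ to at most $R^\eps$. Thus $D_Q(R)\lesssim R^{O(\eps)}$.
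\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sq}]
Let $C_\eps$ be as in Proposition~\ref{prop:largek}. There is $k_0=k_0(\eps)$ such that $(pk)^{C_\eps}\le p^{\eps k}$ for all $p\ge3$ and $k\ge k_0$. For these $k$ we have $D_Q(p^k)\le p^{2\eps k}$. For $k<k_0$, Proposition~\ref{prop:largep} gives $D_Q(p^k)\le(Ck_0^2\log p)^{k_0}\le C'_\eps p^\eps$.
\end{proof}

\section{Restriction bounds over $\Z/N\Z$ for general $N$}\label{sec:final}

\begin{prop}[Local restriction, uniformly in $p$]\label{prop:local}
Let $Q=\xi_1^2+\xi_2^2$. For every $\eps>0$ there is a constant $C_\eps$ such that $\|Ef\|_{L^3(B_R)}\le C_\eps R^\eps\|f\|_{L^3(\Z_p^2)}$ for all odd $p$ and all $R=p^k\geq1$.
\end{prop}
\begin{proof}
If $p\equiv1\pmod4$, a change of variables in $\mathrm{GL}_2(\Z_p)$ turns $Q$ into $Q_{\rm h}$. So we may assume $Q\in\{Q_{\rm e},Q_{\rm h}\}$. We may also assume $\|f\|_3=1$, so that $|u|\le1$, and $k\ge1$.

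Let $S\subseteq B_R$ be a nonempty union of unit balls. Apply Lemma~\ref{lem:set} to $p^kS$, and let $\nu(z)=\nu_{p^kS}(p^kz)$ and $\nu^*=\nu^*_{p^kS}$. Let $\theta\in\cP_R$ and $\xi\in\theta$. Since $|Q(\xi'-\xi)|\le1/R$ for all $\xi'\in\theta$, on $B_R$ we have
$$|u_\theta(x,t)|=|u_\theta(x+t\nabla Q(\xi),0)| .$$
Integrating along these lines and using Plancherel's identity,
$$\int_{B_R}|u_\theta|^2\nu\le R\,\nu^*(-\nabla Q(\xi))\int_\theta|f|^2 .$$
This holds for every $\xi\in\theta$, so the left side is at most $R\int_\theta|f(\xi)|^2\nu^*(-\nabla Q(\xi))\,d\xi$. Each point lies in at most $k+1$ sets $\theta$, the map $\nabla Q$ preserves measure, and $\nu=R$ on $S$. By H\"older's inequality, Theorem~\ref{thm:sq} and Lemma~\ref{lem:set},
$$\int_S|u|^2\le(k+1)D_Q(R)\|\nu^*\|_3\le C_\eps R^\eps|S|^{1/3}.$$
Taking $S=\{z\in B_R:|u(z)|>\lambda\}$ gives $|S|\le(C_\eps R^\eps)^{3/2}\lambda^{-3}$. The set where $|u|\le1/R$ contributes at most $1$ to $\int_{B_R}|u|^3$. Integrating over $1/R\le\lambda\le1$ costs a factor $\log R$. The proposition follows after renaming $\eps$.
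\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $N=p^k$, regard $f$ as a function on $\Z_p^2$. Then $\cE_Nf(z)=Ef(z/p^k)$, and the points $z/p^k$ represent the unit balls of $B_N$. So this case is Proposition~\ref{prop:local}.

Now let $N=p_1^{k_1}\cdots p_s^{k_s}$. By the Chinese remainder theorem, $\cE_N$ is the tensor product of the operators $\cE_{p_i^{k_i}}$, up to multiplying $(x,t)$ by a unit in each factor. Applying the estimate for one factor at a time, we see that $\cE_N$ has norm at most $C_\eps^sN^\eps$ from $L^3$ to $\ell^3$. Since $N\ge s!$, we have $C_\eps^s\le C'_\eps N^\eps$.
\end{proof}

The last proof is Tao's $\eps$-removal argument \cite{Tao}, arranged so that no power of $p$ is lost.

\begin{proof}[Proof of Theorem~\ref{unif}]
Let $\|f\|_3=1$, and let $S\subset\Q_p^3$ be a union of $s$ unit balls. It suffices to show that $\|Ef\|_{L^3(S)}\le C_\delta s^\delta$ for every $\delta>0$. Indeed, applying this to the level sets of $Ef$ in $B_R$ gives a weak type bound, uniform in $R$, at every exponent above $3$. Since $|Ef|\le1$, the strong bounds on $\Q_p^3$ follow, and they contain the bounds for $\cE_{p^k}$.

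First consider at most $s$ balls of radius $\rho\ge1$ whose centres $z_i$ are more than $s\rho^2$ apart. Put $e_z(\xi)=\chi(z\cdot(\xi,Q(\xi)))$, and let $f_i$ be the average of $fe_{z_i}$ over balls of radius $1/\rho$. Then $Ef(z_i+z)=Ef_i(z)$ for $|z|\le\rho$. By rescaling and the Gauss sum formula, the average of $e_z$ over a ball of radius $1/\rho$ has modulus at most $\rho^2/|z|$. So on each such ball, the normalized Gram matrix of the $e_{z_i}$ has norm at most $2$. Hence $\sum_i\|f_i\|_2^2\le2\|f\|_2^2$. Also $\|f_i\|_\infty\le\|f\|_\infty$, so interpolation gives $\sum_i\|f_i\|_3^3\le2$. By Proposition~\ref{prop:local}, the integral of $|Ef|^3$ over the union of these balls is at most $C_\eps\rho^{3\eps}$.

Now let $\rho_0=1$, and let $\rho_{i+1}$ be the largest power of $p$ not exceeding $s\rho_i^2$. Then $\rho_i\le\rho_{i+1}$ and $\rho_i\le s^{2^i}$. Points in different balls of radius $\rho_{i+1}$ are more than $s\rho_i^2$ apart. Fix an integer $J\geq1$. For each $z\in S$ there is an $i<J$ with
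$$|S\cap(z+B_{\rho_{i+1}})|\le s^{1/J}|S\cap(z+B_{\rho_i})| .$$
Let $S_i$ be the set of $z\in S$ for which this holds. Each ball of radius $\rho_{i+1}$ contains at most $s^{1/J}$ balls of radius $\rho_i$ that meet $S_i$. So $S_i$ is covered by at most $s^{1/J}$ families of the kind just treated, and
$$\int_S|Ef|^3\le C_\eps J\,s^{1/J+3\cdot2^J\eps}.$$
Choose $J$ large and then $\eps$ small.
\end{proof}

\end{document}
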